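\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cW}{\mathcal W}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\ext}{{\textstyle\bigwedge}}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{theoalph}{Theorem}
\renewcommand{\thetheoalph}{\Alph{theoalph}}
\newtheorem{coralph}[theoalph]{Corollary}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\begin{document}

\title[Entropy rigidity for hyperbolic SRB measures]{Entropy rigidity for hyperbolic SRB measures in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

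\begin{abstract}
Consider a $C^\infty$ diffeomorphism, or a $C^\infty$ flow without fixed points, on a closed manifold of any dimension. We show that if a hyperbolic SRB measure has maximal entropy, then the derivative preserves a flag of subbundles, smooth along both stable and unstable manifolds, each of whose quotients is purely contracted or purely expanded. We assume neither uniform hyperbolicity, nor pinching, nor an invariant volume, symplectic or contact form. For bunched transitive Anosov flows the flag is $C^\infty$ on the whole manifold, and it exists if and only if the SRB measure of some smooth time change has maximal entropy.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A hyperbolic system has two distinguished invariant measures. The \emph{SRB measure} has absolutely continuous conditionals on unstable manifolds, and is the invariant volume when there is one. The \emph{measure of maximal entropy}, or \emph{MME}, depends only on the topological dynamics. Entropy rigidity is the expectation that they agree only for very special systems.

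Katok \cite{Ka} proved that for the geodesic flow of a negatively curved surface they agree only in constant curvature. His conjecture that in higher dimension they agree only for locally symmetric metrics was proved near real and complex hyperbolic metrics by Humbert \cite{Hu}, and in general in a recent preprint of OpenAI \cite{OA}. Outside geometry, the subject has been mostly three-dimensional. Foulon \cite{Fo} treated contact Anosov flows on $3$-manifolds. De Simoi, Leguil, Vinhage and Yang \cite{DLVY} addressed all volume-preserving ones, with the conclusion that the flow is algebraic. Gogolev \cite{Go} pointed out a missing term in one of their expansions and completed their approach in class $C^7$. For the dissipative problem raised in \cite[Question 2]{DLVY}, see \cite{GS}.

As noted in \cite{DLVY}, algebraicity fails in higher dimension. For hyperbolic $A,B\in \mathrm{SL}(2,\mathbb Z)$, the skew product
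\begin{equation}\label{skew}
(x,y)\mapsto (Ax,\,By+\varphi(x)),\qquad (x,y)\in\T^2\times\T^2,
\end{equation}
has volume as its MME, and is in general not smoothly conjugate to a linear map \cite{dlL}. The entropies agree because the derivative is triangular: the nonlinearity sits off the diagonal, where the unstable Jacobian does not see it.

\begin{question}\label{q}
In arbitrary dimension, and with no geometric structure, is such a triangular form the only way for an SRB measure to have maximal entropy?
\end{question}

We show that it is. Let $\Phi$ be the flow of a nowhere vanishing $C^\infty$ vector field $X$ on a closed manifold $M$. Diffeomorphisms are covered by taking suspensions. The derivative acts on the normal bundle $N:=TM/\R X$. An ergodic measure $\mu$ is \emph{hyperbolic} if it has no zero Lyapunov exponent on $N$, and then $N=E^s\oplus E^u$ almost everywhere. We call a flag of invariant subbundles
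$$
0=F_0\subset F_1\subset\dots\subset F_m=N
$$
\emph{separating} if on each quotient $F_i/F_{i-1}$ all exponents have the same sign. The flag $0\subset E^s\subset N$ is separating and is smooth along stable manifolds, but it is usually rough along unstable ones. We call a subbundle \emph{leafwise smooth} if it is $C^\infty$ along both (Definition \ref{defsmooth}).

\begin{theoalph}\label{A}
Let $\Phi$ be a $C^\infty$ flow without fixed points on a closed manifold, and let $\mu$ be an ergodic hyperbolic SRB measure. Assume that $h_\mu(\Phi)=\htop(\Phi)$ or, more generally, that $\mu$ is an equilibrium state of a $C^\infty$ potential. Then $N$ has a leafwise smooth separating flag.
\end{theoalph}

The theorem applies to transitive Anosov systems, to hyperbolic attractors, and to the hyperbolic ergodic components of any smooth invariant volume. It is the counterpart in all dimensions of the regularity of the weak bundles in \cite[Theorem B]{DLVY}.

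\subsection{Anosov flows}

Parry \cite{Pa} made the SRB measure and the MME agree by a time change of low regularity. For Anosov flows, we can use Theorem \ref{A} to decide when a smooth time change does so. Call an Anosov flow \emph{bunched} if for some $t>0$, all $x\in M$ and $*=s,u$,
\begin{equation}\label{bunch}
\|D\Phi^t|_{E^*_x}\|\cdot\|(D\Phi^t|_{E^*_x})^{-1}\|\cdot
\max\big(\|D\Phi^t|_{E^s_x}\|,\ \|(D\Phi^t|_{E^u_x})^{-1}\|\big)<1 .
\end{equation}
This condition is $C^1$-open. It always holds in dimension three, and it holds for geodesic flows in strictly $1/4$-pinched negative curvature.

\begin{theoalph}\label{B}
For a bunched transitive $C^\infty$ Anosov flow on a closed manifold of any dimension, the following are equivalent:
\begin{enumerate}
\item for some $C^\infty$ time change, the SRB measure is the MME;
\item the SRB measure is the equilibrium state of a $C^\infty$ potential;
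\item $N$ has a separating flag which is $C^\infty$ on all of $M$.
\end{enumerate}
Without bunching, \textup{(3)} still implies \textup{(1)} and \textup{(2)}.
\end{theoalph}

Flags with more than two steps are needed. Let $g$ be an Anosov diffeomorphism of $\T^2$ which has a linear stable foliation and is not smoothly conjugate to a linear map. Its unstable foliation is not smooth \cite{Gh}. So the suspension of $g\times g^{-1}$ satisfies (3), while neither of its weak foliations is smooth. For irreducible flows this cannot happen.

\begin{coralph}\label{C}
Let $\Phi$ be a transitive $C^\infty$ Anosov flow. Assume one of the following:
\begin{itemize}
\item[(a)] $E^s$ and $E^u$ have no proper nonzero invariant subbundles that are measurable for the SRB measure;
\item[(b)] $\Phi$ is bunched, and $E^s$ and $E^u$ have no proper nonzero continuous invariant subbundles.
\end{itemize}
Then the SRB measure of some $C^\infty$ time change is its MME if and only if one of the two weak foliations is $C^\infty$.

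Condition \textup{(b)} holds for every $C^\infty$ flow, conservative or not, which is $C^1$-close to the geodesic flow of a closed, odd-dimensional, strictly $1/4$-pinched negatively curved manifold.
\end{coralph}

We do not claim that the flag of Theorem \ref{A} is continuous in general, and we do not treat finite regularity.

\subsection{Outline of the proof and relation to earlier techniques}

The entropy hypothesis gives an identity $\langle\tau,\sigma\rangle=1$, where $\sigma$ is a volume element of $E^s$ which is smooth along stable manifolds, and $\tau$ is a volume element of $(E^u)^\perp$ which is smooth along unstable manifolds. The main step shows that such an identity between two objects, rough in complementary directions, always has a smooth explanation. The terms below are defined in Subsection \ref{ssbundles}.

\begin{theoalph}\label{D}
Let $\mu$ be an ergodic hyperbolic SRB measure, $V$ a smooth equivariant vector bundle, and $\ell\subset V$ an $s$-regular invariant line. Then the smallest $u$-smooth subbundle containing $\ell$ is also $s$-smooth.
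\end{theoalph}

To prove this, we expand the intersection of a stable and an unstable manifold by the Lagrange inversion formula. This makes the problem linear in a certain jet of the stable manifold, and an integration by parts then produces smooth sections of the subbundle.

We next take the smallest algebraic group $G$ to which the derivative has a leafwise smooth reduction. By Theorem \ref{D}, the square of a principal minor is a character of $G$. This forces every composition series of $G$ to be separating.

The closest earlier work is \cite{OA}. There the polynomial relations satisfied by jets of leaves are used to build families of conormal forms with coefficients smooth along both foliations. This is a result of the same type as Theorem \ref{D}, for geodesic flows in negative curvature. That paper works in symplectic charts, and goes on to analyze a Lie algebra of formal contact symmetries. We use none of its results. The study of one invariant bundle along the opposite leaves, modulo smooth terms, goes back to the templates of Tsujii and Zhang \cite{TZ}. The finite-dimensional spaces of Subsection \ref{ssrel} are a linear version of nonstationary normal forms \cite{GK,KS}; compare the cocycle normal forms in \cite{BEFR}. The group $G$ is a variant of Zimmer's algebraic hull \cite{Zi,Fe}.

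\section{Preliminaries}

Throughout, $\mu$ is an ergodic hyperbolic measure. We may assume that $d_s=\dim E^s$ and $d_u=\dim E^u$ are positive, as otherwise there is nothing to prove. We fix $t_0>0$ such that $f:=\Phi^{t_0}$ is ergodic for $\mu$. We write $\cW^s(x)$ and $\cW^u(x)$ for the strong Pesin manifolds and $\cW^{cs}(x)$ for the weak stable manifold. On a strong manifold, ``almost everywhere'' refers to the conditional measures of $\mu$.

\subsection{Equivariant bundles}\label{ssbundles}

A \emph{smooth equivariant bundle} is a $C^\infty$ vector bundle over $M$ with a $C^\infty$ linear lift of $\Phi$. This class is closed under duals, sums, tensor operations, and the passage from $V$ to its bundle $J^rV$ of $r$-jets of sections. A measurable invariant subbundle of such a bundle is the direct sum of its intersections with the Oseledets spaces.

\begin{defi}\label{defsmooth}
Let $*\in\{s,u\}$. A measurable section of a smooth fibre bundle over $M$ is \emph{$*$-smooth} if, for almost every $x$, it agrees at $x$ and almost everywhere near $x$ in $\cW^*(x)$ with a $C^\infty$ section over a neighbourhood of $x$ in $\cW^*(x)$. It is \emph{leafwise smooth} if it is both $s$-smooth and $u$-smooth.
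\end{defi}

Subbundles are regarded as sections of Grassmann bundles. Suppose that the conditional measures have full support, as they do for a smooth volume or for the SRB measure of a transitive Anosov flow. Then, by recurrence, an invariant $*$-smooth section is smooth along the whole of almost every $\cW^*(x)$.

\begin{defi}
A measurable invariant line $\ell\subset V$ is \emph{$s$-regular} if there are an invariant set $\Omega$ of full measure and $C^\infty$ line bundles $\ell^y\subset V|_{\cW^{cs}(y)}$, depending measurably and equivariantly on $y\in\Omega$, such that $\ell^y=\ell$ on $\Omega\cap\cW^{cs}(y)$.
\end{defi}

\subsection{General facts from Pesin theory}\label{sspesin}

We use the following standard facts \cite{BP,LY}. The first two also hold for stable manifolds and $f^{-1}$.

\smallskip
\noindent\textbf{(P1)} \emph{Charts.} There are $\chi>0$ and a measurable family of embeddings $\iota_x$ of the closed unit ball of $\R^{d_u}$ onto discs $D_x\subset\cW^u(x)$, with $\iota_x(0)=x$, such that
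$$
f^{-1}\circ\iota_x=\iota_{f^{-1}x}\circ g_x,\qquad \|Dg_x\|\le e^{-\chi}.
$$
The norm of $Dg_x(0)^{-1}$, and for each $l$ the $C^l$ norms of $\iota_x$ and $g_x$, are bounded independently of $x$. These are the local unstable manifolds in Lyapunov charts, rescaled by their slowly varying size.

\smallskip
\noindent\textbf{(P2)} \emph{Partitions.} There is a measurable partition $\xi$ whose atom $\xi(x)$ is a bounded neighbourhood of $x$ in $\cW^u(x)$. The sets $\xi_n(x):=f^{-n}\xi(f^nx)$, $n\in\mathbb Z$, decrease with $n$, exhaust $\cW^u(x)$, and have diameter tending to $0$ as $n\to+\infty$. We write $\mu^\xi_x$ for the conditional measures. If $\mu$ is SRB, they are equivalent to Lebesgue measure.

\smallskip
\noindent\textbf{(P3)} \emph{Blocks.} There is an increasing sequence of compact sets $\cK$, with measure tending to $1$, on which $\cW^u_{\rm loc}$ and $\cW^{cs}_{\rm loc}$ have uniform size and vary continuously in the $C^\infty$ topology. The holonomy along the leaves $\cW^{cs}_{\rm loc}(y)$, $y\in \cK$, between smooth transversals is absolutely continuous. There is $\alpha>0$, independent of $\cK$, such that the local unstable manifolds of nearby $x,z\in\cK$ are $C_\cK\, d(x,z)^\alpha$-close. The last property holds because the two backward orbits stay in the same charts for a time proportional to $|\log d(x,z)|$, during which the graph transform contracts.

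\smallskip
Let $V$ be a smooth equivariant bundle. Trivialize $V^*$ over $D_x$ by radial parallel transport, and measure $C^l$ norms of sections in the chart $\iota_x$. Let $T$ denote push-forward by $f$, taking sections of $V^*$ over $D_x$ to sections over $D_{fx}$. Then $T^n\beta=c_n\cdot(\beta\circ g^{(n)})$, where $g^{(n)}$ is a composition of $n$ maps $g_y$ and $c_n$ is a product of $n$ matrices. The chain rule gives $\|g^{(n)}\|_{C^l}\le C_le^{-\chi n}$, and hence $\|c_n\|_{C^l}\le C_le^{Kn}$ with $K$ independent of $l$. By Taylor's formula, if the $k$-jet of $\beta$ at $x$ vanishes, then
\begin{equation}\label{flat}
\|T^n\beta\|_{C^l}\le C_{k,l}\,e^{(K-(k+1)\chi)n}\,\|\beta\|_{C^{k+l+1}} .
\end{equation}

\subsection{Coding and equilibrium states}

\begin{theorem}[\cite{LMN}, Main Theorem and its detailed version]\label{coding}
There are a suspension flow over a countable Markov shift, with bounded positive H\"older roof, and a H\"older semiconjugacy $\pi$ to $\Phi$ with the following properties. The map $\pi$ is finite-to-one on a set which carries every invariant probability measure and whose image has full $\mu$-measure. The bundle $\pi^*N$ has a H\"older invariant splitting which, for every invariant probability measure, is the splitting into negative and positive exponents.
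\end{theorem}

\begin{theorem}[\cite{Sa,BS}]\label{gibbs}
Let $g$ be a function on a full shift with countable alphabet, with uniformly bounded oscillation on $1$-cylinders and exponentially decaying variations. Suppose that $h_{\nu'}+\int g\,d\nu'\le0$ for every invariant probability measure $\nu'$ carried by a finite subalphabet. Let $\nu$ be an ergodic probability measure with $g\in L^1(\nu)$ and $h_\nu+\int g\,d\nu=0$. Then the $\nu$-measure of every $n$-cylinder is comparable, with a uniform constant, to the exponential of the $n$-th Birkhoff sum of $g$ on it.
\end{theorem}

\section{Entropy rigidity for hyperbolic SRB measures}

\subsection{The Jacobian cocycle when SRB=MME}

Let $J^s_t$ and $J^u_t$ be the Jacobians of $D\Phi^t$ on $E^s$ and $E^u$. In this subsection, $\mu$ is an SRB measure and an equilibrium state of $\psi\in C^\infty(M)$, whose pressure we denote by $P$. The case of the MME is $\psi=0$.

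\begin{prop}\label{cohom}
There is a measurable function $u$ such that, almost everywhere,
$$
\log J^u_t(x)=\int_0^t\big(P-\psi(\Phi^{t'}x)\big)\,dt'+u(\Phi^tx)-u(x).
$$
\end{prop}

\begin{proof}
Lift $\mu$ to an ergodic measure of the flow in Theorem \ref{coding}. Entropy is preserved by $\pi$, as it is finite-to-one. Choose a cylinder which is visited by typical orbits and on which the roof is bounded below. The first return map to it is a full shift on a countable alphabet, with an induced probability measure $\nu$.

Let $g_1$ be minus the logarithm of the unstable Jacobian up to the return, and let $g_2$ be the integral of $\psi-P$ up to the return. Both are bounded by a multiple of the return time, so they are $\nu$-integrable. Both have the regularity required in Theorem \ref{gibbs}. By Abramov's formula, the remaining hypotheses of that theorem follow for $g_1$ from Ruelle's inequality and Pesin's formula, and for $g_2$ from the definition of an equilibrium state.

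Comparing the two estimates for the measure of a cylinder, we see that the Birkhoff sums of $g_1-g_2$ are uniformly bounded. Hence $g_1-g_2$ is a measurable coboundary, which gives the equation on the symbolic flow. Averaging the transfer function over the finite fibres of $\pi$, with the conditional measures as weights, gives it on $M$.
\end{proof}

The Jacobian of $D\Phi^t$ on $N$ is smooth, and it is measurably cohomologous to $J^s_tJ^u_t$. So $(J^s_t)^2$ is measurably cohomologous to a smooth positive cocycle. Let $L=M\times\R$ be the equivariant line bundle defined by that cocycle, and put
\begin{equation}\label{defV}
V:=(\ext^{d_s}N)^{\otimes2}\oplus L .
\end{equation}
The square avoids questions of orientation. There is thus a measurable generator $\sigma$ of $(\ext^{d_s}E^s)^{\otimes 2}$ such that $\ell:=\R(\sigma,1)\subset V$ is invariant. Let $\tau$ be the generator of $(\ext^{d_s}(E^u)^\perp)^{\otimes2}$ with $\langle\tau,\sigma\rangle=1$. The line $\ell':=\R(\tau,-1)\subset V^*$ is invariant and annihilates $\ell$.

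\begin{lemma}\label{livsic}
The line $\ell$ is $s$-regular, and the line $\ell'$ is $u$-smooth.
\end{lemma}

\begin{proof}
Along $\cW^{cs}(x)$, the bundle $E^s$ is the tangent bundle of the leaf modulo $X$, so it is smooth. It remains to consider $v:=\log|\sigma|$. We have $v(\Phi^tx)-v(x)=\int_0^t\kappa(\Phi^{t'}x)\,dt'$, where $\kappa$ is a smooth function on a Grassmann bundle evaluated at $E^s$.

Take a compact set of measure greater than $1/2$ on which $v$ is continuous. Let $\Omega$ consist of the regular points whose forward orbits visit it with frequency greater than $1/2$. If $x,y\in\Omega$ lie on one strong stable manifold, they visit that set simultaneously at arbitrarily large times. Therefore
$$
v(y)-v(x)=\int_0^\infty\big(\kappa(\Phi^tx)-\kappa(\Phi^ty)\big)\,dt .
$$
The integrand and all its derivatives in $y\in\cW^s(x)$ decay exponentially, locally uniformly. So the formula extends $v$ smoothly to $\cW^s(x)$, and the cohomological equation extends it equivariantly to $\cW^{cs}(x)$. The argument for $\tau$ is the same with time reversed.
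\end{proof}

\subsection{Approximate relations and the unstable hull}\label{ssrel}

The SRB property is not used in this subsection, so its results also hold along stable manifolds. Let $V$ be any smooth equivariant bundle and $E\subset V$ a measurable invariant subbundle. A \emph{relation} for $E$ is a $C^\infty$ section of $V^*$, over an open subset of an unstable manifold, which annihilates $E$ almost everywhere. We write $|\beta|_E$ for the pointwise norm of the restriction of a section $\beta$ to $E$.

\begin{prop}\label{approx}
For every $m\ge0$ there is $K_m>0$ with the following property. For every $\lambda\ge1$ there are an integer $k'$ and a measurable family of finite-dimensional spaces $R_x$ of relations on $\cW^u(x)$ such that, for every measurable set $\cK$ and almost every $x\in\cK$, there is $C>0$ for which
\begin{equation}\label{loj}
\inf_{\rho\in R_x}|j^m_x(\beta-\rho)|\le
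Ce^{K_mn}\Big(e^{-\lambda n}\|\beta\|_{C^{k'}}+\esssup_{\cK\cap\xi_n(x)}|\beta|_E\Big).
\end{equation}
Here $\beta$ is any smooth section of $V^*$ over $D_x$, $j^m_x$ is the $m$-jet along the leaf, and $n$ ranges over a set of integers of positive asymptotic density which does not depend on $\beta$. For these $n$, the diameter of $\xi_n(x)$ is at most $Ce^{-\chi n}$.
\end{prop}

The point is that $K_m$ does not depend on $\lambda$.

\begin{proof}
\emph{Step 1: reduction to finite dimension.} Choose $k\ge m$ with $(k+1)\chi\ge K+\lambda+3$, and put $k'=k+m+1$. Identify $k$-jets at the centre of $D_x$ with polynomials of degree at most $k$. The operator $T$ induces a bounded cocycle, with bounded inverse, on these jets. Write $j_n$ for the $n$-th iterate of a jet $j$. Let $S_x$ be the sum of the Oseledets spaces with exponent at least $-\lambda-1$, and $S'_x$ the sum of the others.

If $j\in S_x$, then $|j_{-n}|\le C(x)e^{(\lambda+2)n}|j|$. The section $j_{-n}-Tj_{-n-1}$ has zero $k$-jet, so by \eqref{flat}
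$$
\|T^nj_{-n}-T^{n+1}j_{-n-1}\|_{C^l}=O(e^{-n})\qquad\text{for every }l.
$$
Hence $\hat\jmath:=\lim T^nj_{-n}$ is a smooth section over $D_x$ with $k$-jet $j$. These sections form a measurable family of finite-dimensional spaces $P_x$, and $T\colon P_x\to P_{fx}$ is an isomorphism. By this equivariance they extend to all of $\cW^u(x)$.

If $j'\in S'_x$, then $|j'_i|\le C(x)e^{-(\lambda+1)i}|j'|$ for $i\geq 0$. Applying \eqref{flat} to the terms of
$$
T^nj'=j'_n+\sum_{i=1}^nT^{n-i}(Tj'_{i-1}-j'_i)
$$
gives $\|T^nj'\|_{C^m}\le C(x)e^{-\lambda n}|j'|$. Now let $\beta$ have $k$-jet $j+j'\in S_x\oplus S'_x$. Since $\beta-\hat\jmath-j'$ has zero $k$-jet, we obtain
\begin{equation}\label{slow}
\|T^n(\beta-\hat\jmath)\|_{C^m}\le C(x)e^{-\lambda n}\|\beta\|_{C^{k'}} .
\end{equation}

\emph{Step 2: the finite-dimensional estimate.} Let $R_x\subset P_x$ consist of the sections which annihilate $E$ almost everywhere on $\xi(x)$. As $\xi(fx)\subset f\xi(x)$, we have $TR_x\subset R_{fx}$. The dimension of $R_x$ is thus nondecreasing along orbits, hence almost everywhere constant, and $TR_x=R_{fx}$. By (P2), the elements of $R_x$ are relations on the whole leaf.

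The expression $\int|\eta|_E\,d\mu_x^\xi$ is a norm on the finite-dimensional space $P_x/R_x$. After replacing $\xi$ by some $\xi_i$, we can therefore find $\delta>0$ and a set $\Gamma$ of positive measure on which $\xi(x)\subset D_x$ and
$$
\int|\eta|_E\,d\mu^\xi_x\ge2\delta\dist_{C^m}(\eta,R_x)\qquad\text{for all }\eta\in P_x .
$$
Also $|\eta|_E\le\dist_{C^m}(\eta,R_x)$ almost everywhere on $\xi(x)$. So if $x\in\Gamma$ and $\mu_x^\xi(S)\ge1-\delta$, then
\begin{equation}\label{finite}
\dist_{C^m}(\eta,R_x)\le\delta^{-1}\esssup_{S\cap\xi(x)}|\eta|_E .
\end{equation}

\emph{Step 3: conclusion.} By the martingale convergence theorem, $\mu^\xi_{f^nx}(f^n\cK)\to1$ for almost every $x\in\cK$. For large $n$ with $f^nx\in\Gamma$, apply \eqref{finite} at $f^nx$, with $\eta=T^n\hat\jmath$ and $S=f^n\cK$. Together with \eqref{slow}, this gives $\rho\in R_x$ such that
$$
\|T^n(\beta-\rho)\|_{C^m}\le C\Big(e^{-\lambda n}\|\beta\|_{C^{k'}}+e^{Kn}\esssup_{\cK\cap\xi_n(x)}|\beta|_E\Big).
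$$
Pulling back $m$-jets costs an exponential factor whose rate is independent of $\lambda$. This proves \eqref{loj}. Finally, $\xi_n(x)\subset f^{-n}D_{f^nx}$, which bounds the diameter.
\end{proof}

\begin{corollary}\label{hull}
Let $W_x\subset V_x$ be the common kernel of the values at $x$ of all relations for $E$ defined near $x$. Then $W$ is a measurable invariant $u$-smooth subbundle containing $E$, and it is contained in every $u$-smooth subbundle containing $E$.
\end{corollary}

We call $W$ the \emph{unstable hull} of $E$. The \emph{stable hull} is defined in the same way.

\begin{proof}
Take $m=0$, $\lambda>K_0$ and $\cK=M$. If $\beta$ is a relation near $x$, extend it to $D_x$ with a cutoff. The right side of \eqref{loj} then tends to $0$, so
\begin{equation}\label{values}
W_x^\perp=\{\rho(x):\rho\in R_x\}.
\end{equation}
Thus $W$ is measurable. It is invariant by its definition, so its rank is almost everywhere constant. Choose relations whose values at a typical $x$ form a basis of $W_x^\perp$. They remain independent near $x$, so they span $W^\perp_y$ for almost every nearby $y\in\cW^u(x)$. Hence $W$ is $u$-smooth and contains $E$. If $W'\supset E$ is $u$-smooth, then smooth local frames of $(W')^\perp$ are relations, and so $W\subset W'$.
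\end{proof}

\subsection{Smoothness of the unstable hull along stable manifolds}

We need a consequence of the Lagrange inversion formula. Below, $k\in\mathbb N^b$ is a multi-index.

\begin{lemma}\label{lagrange}
Let $a$ and $g$ be smooth maps from a fixed ball around $0\in\R^b$ to $\R$ and $\R^b$ respectively, with $\|a\|_{C^{r+1}}=O(1)$ and $\|g\|_{C^{r+2}}=O(\varepsilon)$ for a small $\varepsilon$. If $a$ vanishes at the fixed point of $g$, then
$$
\sum_{|k|\le r}\frac1{k!}\,\partial^k(a\,g^k)(0)=O(\varepsilon^{r+1}).
$$
\end{lemma}

\begin{proof}
Write $g=\varepsilon\bar g$. For small $t$, let $p(t)$ be the fixed point of $t\bar g$, and set
$$
H(t):=\frac{a(p(t))}{\det\big(I-tD\bar g(p(t))\big)} .
$$
Then $H$ has bounded $C^{r+1}$ norm on a fixed interval around $0$. By the Lagrange--Good formula \cite{Gd}, its Taylor series at $0$ is $\sum_k t^{|k|}\partial^k(a\bar g^k)(0)/k!$. Since $H(\varepsilon)=0$, Taylor's formula gives the claim.
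\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
Let $W$ be the unstable hull of $\ell$, and let $Z\subset V^*$ be the stable hull of $W^\perp$. We must show that $Z=W^\perp$. Both have constant rank, so it suffices to prove that $Z_x$ annihilates $W_x$ at one typical point $x$. Here ``typical'' means that $x$ lies in the countably many sets of full measure used below.

Let $K_0^s$ be the constant of Proposition \ref{approx} for $W^\perp\subset V^*$ along stable manifolds, with $m=0$. Fix $r$ so large that
\begin{equation}\label{choicer}
\tfrac14\,\alpha\chi\,(r+1)>K^s_0 .
\end{equation}

\emph{Step 1: the jets of the stable data.} Put $b=d_s+1$ and $\nu=\#\{k\in\mathbb N^b:|k|\le r\}$. For $y\in\Omega$, consider the sections of $V^*$ near $y$ whose restriction to $\ell^y$ has zero $r$-jet at $y$ along $\cW^{cs}(y)$. Let $\widehat E_y\subset(J^r_yV^*)^*$ be their annihilator. This defines an invariant subbundle of rank $\nu$. Hence
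$$
\mathbf E:=\ext^\nu\widehat E\ \subset\ \mathbf V:=\ext^\nu(J^rV^*)^*
$$
is an invariant line in a smooth equivariant bundle. Let $\mathbf W$ be its unstable hull.

Fix a small unstable disc on which Lebesgue almost every point is typical and on which $\mathbf W$ is smooth. Take coordinates $(q,p)\in\R^{d_u}\times\R^b$ in which the disc is $\{p=0\}$, and trivialize $V$. By Fubini's theorem there is a constant covector $\beta_0$ which is nonzero on $\ell$ at almost every point of the disc. For such a point $y$, write $\cW^{cs}_{\rm loc}(y)$ as a graph $q=F_y(p)$. Let $\sigma_y(p)$ be the generator of $\ell^y$ over this graph with $\langle\beta_0,\sigma_y(p)\rangle=1$. The functionals
$$
\phi_{y,k}(\beta):=\frac1{k!}\,\partial_p^k\big\langle\beta(F_y(p),p),\,\sigma_y(p)\big\rangle\Big|_{p=0},\qquad |k|\le r,
$$
form the basis of $\widehat E_y$ dual to the jets of the sections $p^k\beta_0$. Their wedge product $\mathbf e(y)$ spans $\mathbf E_y$.

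Let $\Theta_k\colon\mathbf V\to(J^rV^*)^*$ be the contraction with $\pm\ext_{i\ne k}\,j^r(p^i\beta_0)$. These maps are smooth along the disc, and with the right signs
\begin{equation}\label{theta}
\Theta_k\,\mathbf e(y)=\phi_{y,k}.
\end{equation}
Regard $V$ as the subbundle of $(J^rV^*)^*$ consisting of evaluations. Then $\Theta_0\mathbf E=\ell$ almost everywhere. A smooth covector field annihilating $V$, composed with $\Theta_0$, is therefore a relation for $\mathbf E$. Hence $\Theta_0\mathbf W\subset V$. On some nonempty open subset of the disc the rank of $\Theta_0|_{\mathbf W}$ is constant. There $\Theta_0\mathbf W$ is a smooth bundle containing $\ell$ almost everywhere, so it contains $W$.

Choose a typical point $x$ in this open set. Replacing $q$ by $q-F_x(p)$ does not change the maps $\Theta_k$, so we may assume that $x=(0,0)$ and $\cW^{cs}_{\rm loc}(x)=\{q=0\}$. Let $w\in W_x$ be arbitrary, and take a smooth section $\mathbf w$ of $\mathbf W$ with $\Theta_0\mathbf w(x)=w$. On sections $\beta=\beta(q)$ that do not depend on $p$, we can write
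$$
(\Theta_k\mathbf w)(\beta)=\sum_{|l|\le r}\langle\partial_q^l\beta,\,e_{k,l}\rangle
$$
with smooth $V$-valued functions $e_{k,l}(q)$. We have $e_{0,l}=0$ for $l\ne0$, and $e_{0,0}(0)=w$. Define a smooth section of $V$ on a full neighbourhood of $x$ by
\begin{equation}\label{defs}
s(q,p):=\sum_{|k|,|l|\le r}(-1)^{|l|}\,p^k\,\partial_q^le_{k,l}(q).
\end{equation}
Then $s(x)=w$. We will show that $s$ lies in $W$ to high order along $\cW^s(x)$.

\emph{Step 2: moving a relation to the leaf of $x$.} By Lusin's theorem and \eqref{values}, we may arrange that the blocks in (P3) have two further properties. First, $\ell^y$ varies continuously in the $C^\infty$ topology. Second, for $z$ in a block, every unit covector in $W_z^\perp$ extends to a relation for $\ell$ on $\cW^u_{\rm loc}(z)$, with each $C^l$ norm bounded uniformly on the block. Fix a block $\cK\ni x$. Constants may now depend on $x$, $\cK$ and $\mathbf w$, but not on $z$.

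Let $z\in\cK\cap\cW^s_{\rm loc}(x)$ be typical and close to $x$, and put $\varepsilon=d(x,z)^{\alpha/2}$. Over a fixed ball, $\cW^u_{\rm loc}(z)$ is a graph $p=G(q)$, and $z=(0,G(0))$. By (P3), all derivatives of $G$ are bounded and $\|G\|_{C^0}=O(\varepsilon^2)$. Interpolation gives $\|G\|_{C^{r+2}}=O(\varepsilon)$. Let $\theta=\theta(q)$ be one of the bounded relations on this graph, and let $\zeta(q)$ be a monomial of degree at most $r$.

Let $y\in\cK\cap\{p=0\}$ lie in a small fixed neighbourhood of $x$. The leaves $\cW^{cs}_{\rm loc}(y)$ and $\cW^u_{\rm loc}(z)$ meet at the point whose $p$-coordinate is the fixed point of $g:=G\circ F_y$. Since $\mu$ is SRB and the holonomy is absolutely continuous, for almost every such $y$ this point lies in $\Omega$, and $\theta$ annihilates $\ell=\ell^y$ there. So Lemma \ref{lagrange} applies to $a(p)=\langle(\zeta\theta)(F_y(p)),\sigma_y(p)\rangle$ and gives
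\begin{equation}\label{almost}
\sum_{|k|\le r}\phi_{y,k}(\zeta\theta G^k)=O(\varepsilon^{r+1}).
\end{equation}
Define a section of $\mathbf V^*$ along the disc near $x$ by
$$
B_\zeta:=\sum_{|k|\le r}\Theta_k^*\,j^r(\zeta\theta G^k).
$$
It is smooth, and each of its $C^l$ norms is bounded independently of $z$. The norm of $\mathbf e$ is bounded below on $\cK$ near $x$. So \eqref{theta} and \eqref{almost} give $|B_\zeta|_{\mathbf E}=O(\varepsilon^{r+1})$ almost everywhere on $\cK$ near $x$.

After multiplying by a fixed cutoff, apply Proposition \ref{approx} to $\mathbf E$, with $m=r$ and $\lambda\ge3K_r$. The admissible integers have a positive density, so the ratio of consecutive ones tends to $1$. For small $\varepsilon$ we can thus choose an admissible $n$ with
$$
(r+1)|\log\varepsilon|\le\lambda n\le\tfrac32(r+1)|\log\varepsilon| .
$$
Then $e^{K_rn}\le\varepsilon^{-(r+1)/2}$, and the $r$-jet of $B_\zeta$ at $x$ is within $O(\varepsilon^{(r+1)/2})$ of the jet of a relation for $\mathbf E$. Such a relation annihilates $\mathbf w$ almost everywhere near $x$, hence identically. Therefore
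\begin{equation}\label{smalljet}
\big|j^r_x\langle B_\zeta,\mathbf w\rangle\big|=O(\varepsilon^{(r+1)/2}).
\end{equation}

\emph{Step 3: integration by parts.} The expression
$$
\mathcal D\zeta:=\langle B_\zeta,\mathbf w\rangle=\sum_{k,l}\big\langle\partial_q^l(\zeta\theta G^k),\,e_{k,l}\big\rangle
$$
is a scalar differential operator $\mathcal D=\sum_{|i|\le r}h_i\,\partial_q^i$ applied to $\zeta$. Taking $\zeta=q^i$ in \eqref{smalljet} and inducting on $|i|$, we see that the $r$-jet of each $h_i$ at $0$ is $O(\varepsilon^{(r+1)/2})$. Applying the formal adjoint of $\mathcal D$ to the constant function $1$ gives
$$
\sum_{i}(-1)^{|i|}\partial_q^ih_i=\mathcal D^*1=\sum_{k,l}(-1)^{|l|}\langle\theta G^k,\partial_q^le_{k,l}\rangle=\big\langle\theta(q),\,s(q,G(q))\big\rangle .
$$
At $q=0$ the left side is $O(\varepsilon^{(r+1)/2})$, and the right side is $\langle\theta(z),s(z)\rangle$. Since $\theta(z)$ was any unit covector in $W_z^\perp$, we have shown that
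\begin{equation}\label{taylor}
|s(z)|_{W^\perp}\le C\,d(x,z)^{\alpha(r+1)/4}
\end{equation}
for almost every $z\in\cK\cap\cW^s_{\rm loc}(x)$ near $x$.

\emph{Step 4: conclusion.} Apply Proposition \ref{approx} along stable manifolds to the subbundle $W^\perp\subset V^*$ and the section $s$ of $V=V^{**}$, with $m=0$ and $\lambda>K_0^s$. By \eqref{taylor}, the right side of \eqref{loj} is at most
$$
Ce^{K_0^sn}\big(e^{-\lambda n}+e^{-\alpha\chi(r+1)n/4}\big).
$$
This tends to $0$ by \eqref{choicer}. Hence $w=s(x)$ is the value of a relation for $W^\perp$ along $\cW^s(x)$, which means that $Z_x$ annihilates $w$. As $w\in W_x$ was arbitrary, $Z=W^\perp$, and $W$ is $s$-smooth.
\end{proof}

\subsection{From the smooth hull to the flag}

Let $d=d_s+d_u$. Let $\mathcal P$ be the bundle of pairs consisting of a frame of $N$ and a frame of $L$. Its structure group is $H=\mathrm{GL}(d,\R)\times\R^*$. A Zariski closed subgroup $G\subset H$ is \emph{admissible} if $\mathcal P/G$ has an invariant leafwise smooth section. The group $H$ is admissible, so by Noetherianity there is a minimal admissible group $G$. We fix it together with such a section, and call the corresponding frames \emph{$G$-frames}.

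\begin{lemma}\label{tannaka}
Let $U$ be an algebraic representation of $H$. The invariant leafwise smooth subbundles of the associated bundle are exactly those which, in $G$-frames, are given by a fixed $G$-invariant subspace of $U$.
\end{lemma}

\begin{proof}
A $G$-invariant subspace defines a smooth equivariant map from $\mathcal P/G$ to the Grassmann bundle, and hence an invariant leafwise smooth subbundle.

Conversely, such a subbundle, read in $G$-frames, gives an invariant measurable map from $M$ to the space of $G$-orbits in a Grassmannian of $U$. These orbits are locally closed, so their space is countably separated \cite[Theorems 2.1.14 and 3.1.3]{Zi}. By ergodicity the map is almost everywhere equal to one orbit $O=G\cdot U_0$. The $G$-frames in which the subbundle equals $U_0$ define an invariant section of $\mathcal P/G'$, where $G'$ is the stabilizer of $U_0$ in $G$.

This section is leafwise smooth. Indeed, along a leaf near a typical point, lift the section of $\mathcal P/G$ to a smooth frame. In this frame the subbundle is a smooth map with values almost everywhere in the embedded submanifold $O$. Composing with a local retraction onto $O$ changes it only on a null set, and the resulting smooth map to $O=G/G'$ lifts locally to $G$. Thus $G'$ is admissible, and $G'=G$ by minimality.
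\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Let $V$ be the bundle \eqref{defV}, and let $W$ be the unstable hull of $\ell=\R(\sigma,1)$. By Lemma \ref{livsic}, $(\ell')^\perp$ is a $u$-smooth subbundle containing $\ell$, so $(\tau,-1)$ annihilates $W$. By Theorem \ref{D}, $W$ is leafwise smooth.

Fix a typical $x$ and let $G$ act on the fibres over $x$ through a $G$-frame. By Lemma \ref{tannaka}, $g(\sigma,1)\in W_x$ for every $g\in G$. Let $\omega$ be the character by which $G$ acts on $L_x$, and let $\pi^s$ be the projection onto $E^s_x$ along $E^u_x$. Pairing with $(\tau,-1)$, we obtain
\begin{equation}\label{minor}
\det\big(\pi^s g|_{E^s_x}\big)^2=\langle\tau,g\sigma\rangle=\omega(g)\qquad\text{for all } g\in G.
\end{equation}

Take a composition series of $\R^d$ as a $G$-module. It defines an invariant leafwise smooth flag $(F_i)$ in $N$. We claim that this flag is separating.

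Each $F_i$ equals $(F_i\cap E^s)\oplus(F_i\cap E^u)$. So the graded bundle $\bar N=\bigoplus_iF_i/F_{i-1}$ has a splitting $\bar E^s\oplus\bar E^u$ into negative and positive exponents, compatible with the grading. Let $\bar\sigma$ and $\bar\tau$ be generators of $(\ext^{d_s}\bar E^s_x)^{\otimes2}$ and $(\ext^{d_s}(\bar E^u_x)^\perp)^{\otimes2}$ with $\langle\bar\tau,\bar\sigma\rangle=1$. The map $\pi^sg|_{E^s_x}$ preserves the subspaces $F_i\cap E^s_x$, so its determinant can be computed on the graded space. Thus \eqref{minor} becomes
\begin{equation}\label{minorbar}
\langle\bar\tau,g\bar\sigma\rangle=\omega(g)\qquad\text{for all } g\in G.
\end{equation}

The $G$-module $\bar N_x$ is semisimple. In characteristic zero, tensor products of semisimple modules are semisimple \cite{Ch}. Hence $(\ext^{d_s}\bar N_x)^{\otimes2}$ is a direct sum of irreducible modules, which define an invariant splitting of the bundle $(\ext^{d_s}\bar N)^{\otimes2}$. The smallest Lyapunov exponent of this bundle is simple, and its Oseledets line at $x$ is $\R\bar\sigma$. So $\bar\sigma$ lies in a single irreducible summand $U_1$.

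Send $v\in U_1$ to the function $g\mapsto\langle\bar\tau,gv\rangle$ on $G$. This map intertwines the action on $U_1$ with right translations. It is nonzero, hence injective. By \eqref{minorbar} it sends $\bar\sigma$ to a character, which is an eigenvector of all right translations. So $G$ preserves the line $\R\bar\sigma$, and therefore the subspace $\bar E^s_x$. The intersection of $\bar E^s_x$ with each irreducible module $F_i/F_{i-1}$ is then zero or everything. This proves the claim.
\end{proof}

\section{Entropy rigidity for Anosov flows}

In this section $\Phi$ is a transitive $C^\infty$ Anosov flow and $\mu$ is its SRB measure. This measure has local product structure, and its conditional measures have full support in the leaves.

\subsection{From leafwise smoothness to global smoothness}

\begin{lemma}\label{global}
A continuous, invariant, leafwise smooth subbundle $F\subset N$ is $C^\infty$.
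\end{lemma}

\begin{proof}
Passing to an exterior power, we may suppose that $F$ is a line in a smooth equivariant bundle. Use an adapted metric, and rescale the unstable discs of a small radius $\varrho$ to the unit ball. The bounds on $g^{(n)}$ and $c_n$ in Subsection \ref{sspesin} then hold at all points, uniformly in $\varrho$.

On each disc, let $s$ be the generator of $F$ with $|s(0)|=1$ and $\langle s,s(0)\rangle\equiv1$. For small $\varrho$ we have $|s|\le2$. If $s$ is smooth, the chain rule and interpolation give
$$
\frac{\|T^ns\|_{C^k}}{|T^ns(0)|}\le C_ke^{(2K-k\chi)n}\|s\|_{C^k}+C_{k,n},
$$
where $K$ has been enlarged to bound the inverse cocycle as well.

By uniform continuity of $F$, if $\varrho$ is small in terms of $n$, then $T^ns/|T^ns(0)|$ is uniformly within $1/2$ of a constant unit vector. Normalizing it to the generator $s'$ on the image disc is composition with a smooth map whose derivatives are bounded. This increases the $C^k$ norm at most by a factor depending on $k$, plus a constant. So for $k\chi>2K$ we can choose $n$, and then $\varrho$, such that
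$$
\|s'\|_{C^k}\le\tfrac12\|s\|_{C^k}+C .
$$

Start from a typical point, on whose leaf $F$ is smooth. The $C^k$ norms stay bounded along its forward orbit, which is dense. By continuity and the Arzel\`a--Ascoli theorem, $F$ is uniformly $C^{k-1}$ along all unstable leaves, for every large $k$. The same holds along stable leaves, and by invariance along weak stable leaves. Journ\'e's lemma \cite{Jo} states that a function which is uniformly $C^\infty$ along two transverse continuous foliations with uniformly smooth leaves is $C^\infty$. This finishes the proof.
\end{proof}

\begin{lemma}\label{cont}
If $\Phi$ is bunched, every invariant leafwise smooth subbundle $F\subset N$ agrees almost everywhere with a continuous one.
\end{lemma}

\begin{proof}
We have $F=(F\cap E^s)\oplus(F\cap E^u)$, and we identify $E^s$ with $N/E^u$. The bundles $E^u$ and $N/E^u$ are uniformly smooth along unstable leaves. The kernel and image of $F\to N/E^u$ have almost everywhere constant rank, so they are $u$-smooth.

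Let $u(x)$ be the norm of the derivative along $\cW^u(x)$ of either of them, viewed as a section of the Grassmann bundle of $E^u$ or of $N/E^u$. Differentiating the invariance equation and using \eqref{bunch}, we get $u(\Phi^tx)\le\frac12u(x)+C$ for a suitable large $t$. By backward recurrence, $u\le2C$ almost everywhere. Both bundles are therefore uniformly Lipschitz along almost every unstable leaf.

Since $E^s$ and $E^u$ are H\"older, $F$ is uniformly H\"older along these leaves. By symmetry and invariance, the same holds along almost every weak stable leaf. By the local product structure, almost every pair of nearby points is joined by a short path with one leg in each foliation and a typical corner. So $F$ has a H\"older continuous version.
\end{proof}

\subsection{Smooth time changes with SRB=MME}

A time change does not alter $N$, the subbundles $E^s$ and $E^u$ of $N$, or the linear maps induced on $N$ along orbit segments. It multiplies the SRB measure by a positive density. It also preserves bunching, because the left side of \eqref{bunch} is submultiplicative and hence decays exponentially.

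\begin{proof}[Proof of Theorem \ref{B}]
Assume (1) or (2). Theorem \ref{A}, applied to the time change or to $\Phi$ itself, gives a leafwise smooth separating flag. By Lemmas \ref{cont} and \ref{global}, it is $C^\infty$.

Assume (3), without bunching. The splitting $F_i=(F_i\cap E^s)\oplus(F_i\cap E^u)$ holds on a dense set, hence everywhere. So $\ext^{d_u}E^u$ is continuously and equivariantly isomorphic to the tensor product of the determinant lines of the expanded quotients, which is a smooth equivariant bundle. Thus $\log J^u_t$ is continuously cohomologous to $\int_0^t\varphi\circ\Phi^{t'}dt'$ for some $\varphi\in C^\infty(M)$. The SRB measure is then the equilibrium state of $-\varphi$, which is (2).

Replacing $\varphi$ by a long time average, we may assume that $\varphi>0$. For the flow of $X/\varphi$, the cocycle $\log J^u_t$ is cohomologous to $t$. By Ruelle's inequality every invariant measure of this flow has entropy at most $1$, and by Pesin's formula its SRB measure has entropy $1$. This is (1).
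\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
If a weak foliation is $C^\infty$, then $0\subset E^s\subset N$ or $0\subset E^u\subset N$ is a smooth separating flag, and the last assertion of Theorem \ref{B} applies.

Conversely, the first nonzero term $F_1$ of the flag given by Theorem \ref{A} lies in $E^s$ or in $E^u$. In case (b) it is continuous by Lemma \ref{cont}. In either case the hypothesis forces $F_1=E^s$ or $F_1=E^u$. This bundle is continuous, so it is $C^\infty$ by Lemma \ref{global}.

Finally, consider a flow $C^1$-close to a geodesic flow as in the statement. It is transitive, Anosov and bunched. On a fibre $S^{2n}$ of the unit tangent bundle, both $E^s$ and $E^u$ are isomorphic to $TS^{2n}$. A proper nonzero subbundle and its complement would be orientable and have zero Euler classes, whereas the Euler class of $TS^{2n}$ is nonzero. So (b) holds.
\end{proof}

\end{document}
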